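# A counterexample to Rabinowitz's minimal period conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rabinowitz conjectured in 1978 that a nonnegative superquadratic Hamiltonian on $\mathbb R^{2n}$ has periodic solutions of every prescribed minimal period. We disprove this for every $n\ge3$. A smooth, compactly supported perturbation of $|x|^4$ with star-shaped level sets can omit any given compact interval of minimal periods.

## 1. Introduction

Identify $\mathbb R^{2n}$ with $\mathbb C^n$ and consider
$$\dot x=X_H(x)=i\nabla H(x).\tag{1}$$
Rabinowitz [R] proved that (1) has a nonconstant $T$-periodic solution for every $T>0$ if $H\in C^1$ satisfies

- (H1) $H\ge0$;
- (H2) $H(x)=o(|x|^2)$ as $x\to0$;
- (H3) $0<\mu H(x)\le x\cdot\nabla H(x)$ for some $\mu>2$ and all large $|x|$.

He conjectured that there is always a solution whose *minimal* period is $T$; see [Lo2, §3].

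**Previous results.** Ekeland and Hofer [EH] proved the conjecture for $C^2$ Hamiltonians with positive definite Hessian away from the origin. Dong and Long [DL] used index iteration to replace this by a weak convexity condition along the orbit. For reversible Hamiltonians there are results under positivity or partial convexity assumptions by Liu [Li], Zhang [Za] and Zhou [Zo]. For the related equation $\ddot q+\nabla V(q)=0$ with $V$ even, Long [Lo1] obtained minimal period $T$ or $T/3$, and Duan and Wu [DW] recently obtained $T$. To my knowledge, the conjecture under (H1)–(H3) alone has remained open.

**Theorem.** *Let $n\ge3$ and $0<T_-<T_+<\infty$. There is $H\in C^\infty(\mathbb R^{2n})$ such that*

1. *$H(x)=|x|^4$ near the origin and outside a ball;*
2. *$x\cdot\nabla H(x)>0$ for all $x\neq0$;*
3. *no solution of (1) has minimal period in $[T_-,T_+]$.*

Such an $H$ satisfies (H1)–(H3), so the conjecture is false. Taking the interval $[T/K,T]$ shows more: for no constant $K=K(n)$ do (H1)–(H3) guarantee a $T$-periodic solution of minimal period at least $T/K$. The theorem does not address $n=2$, reversible Hamiltonians, or the second-order equation.

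**Method.** Two steps of our construction resemble ideas in the study of the degenerate Jacobi metric by Giambò, Giannoni and Piccione [GGP], although we need none of their theorems.

The first is the Maupertuis separation of an orbit from its time parametrization. We design the energy hypersurfaces first and choose the clock afterwards (§2).

The second is their treatment of the singular boundary. There the boundary condition for criticality holds automatically, and the singularity is resolved by the coordinate $t^2$. The exceptional orbits of a circle action behave similarly. The normal derivative of an invariant function vanishes there automatically, and the coordinate $\zeta^k$ makes the quotient a smooth manifold. A diffeomorphism of this manifold moves critical points onto the exceptional set. This replaces simple orbits by $k$-fold covers of short orbits (§3).

Sections 4 and 5 supply the circle actions. Among the ideas used are virtual periods [CMY], averaging over a periodic flow [M], isotropic neighbourhoods [We], and a monotone coordinate as in Wilson's plugs [Wi].

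## 2. Reduction to hypersurfaces

Write $x=(z_1,\dots,z_n)$, $\omega(\xi,\eta)=\langle i\xi,\eta\rangle$ and $\lambda_x=\frac12\omega(x,\cdot)$. The function $I_j=\pi|z_j|^2$ generates the rotation $z_j\mapsto e^{2\pi it}z_j$. Put
$$DH=x\cdot\nabla H=2\lambda(X_H).$$

Call a smooth function $H$ *starlike* if $H(0)<1$, $H\to\infty$ at infinity, and $DH>0$ off the origin. Convex combinations of starlike functions are starlike. All hypersurfaces below have the form $\Sigma=\{H=1\}$ with $H$ starlike.

A *closed orbit* $\gamma$ is always traversed exactly once. Its *action* is $\int_\gamma\lambda$. Let $G_\Sigma$ be the positively $2$-homogeneous function equal to $1$ on $\Sigma$. The minimal periods of $X_{G_\Sigma}$ on $\mathbb C^n\setminus0$ are exactly the actions of closed orbits on $\Sigma$.

Take any set of roots of unity that are eigenvalues of the monodromy of $\gamma$. Let $m$ be the least common multiple of their orders, with $m=1$ for the empty set. We call $m$ times the minimal period a *virtual period* of $\gamma$, and $m$ times the action a *virtual action*. The eigenvalues other than $1$ are those of the linearized Poincaré map in $\Sigma$, so virtual actions depend only on $\Sigma$.

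**Lemma 1** ([CMY]). *Let $X_\nu\to X$ in $C^1_{\rm loc}$, with $X$ complete. Suppose $x_\nu$ has minimal period $T_\nu$ under $X_\nu$, and that $x_\nu\to x$, $X(x)\ne0$ and $T_\nu\to T\in(0,\infty)$. Then $T$ is a virtual period of the orbit of $x$.*

*Proof.* The number $T$ is $m$ times the minimal period of $x$, for some integer $m$. On a transversal at $x$, the Poincaré maps $P_\nu$ converge in $C^1$ to $P$. For large $\nu$ they have points $y_\nu\to x$ of exact period $m$. Put $S=dP(x)$.

Let $e$ be a proper divisor of $m$. The vectors
$$\xi_l=P_\nu^{(l+1)e}(y_\nu)-P_\nu^{le}(y_\nu),\qquad 0\le l<m/e,$$
sum to zero. They satisfy $\xi_0\ne0$ and $\xi_{l+1}=(S^e+o(1))\xi_l$. Dividing by $|\xi_0|$ and passing to a subsequence shows that $\sum_lS^{le}$ is singular. Hence $S$ has an eigenvalue $\mu$ with $\mu^m=1\ne\mu^e$.

This holds for every proper divisor $e$. So the orders of the eigenvalues that are $m$-th roots of unity have least common multiple $m$. ∎

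Fix $\kappa=T_+/T_->1$. A *window* is an interval $[t,\kappa t]$ with $t>0$. A pair $(\Sigma,W)$ is *free* if no closed orbit on $\Sigma$ has action in the window $W$. Let $\sim$ be the equivalence relation on free pairs generated by three moves.

- **Rescaling:** $(\Sigma,W)\sim(c\Sigma,c^2W)$.
- **Sliding:** $(\Sigma,W)\sim(\Sigma,W')$ if an open interval containing $W\cup W'$ contains no action of $\Sigma$.
- **Deformation:** $(\Sigma_0,W)\sim(\Sigma_1,W)$ if they are joined by a smooth family of free pairs $(\Sigma_\tau,W)$ with the following property. Each closed orbit of each $\Sigma_\tau$ that has a virtual action in $W$ has a neighbourhood in which all the hypersurfaces of the family coincide.

**Proposition 2.** *Let $\Sigma=\{\pi|x|^2=1\}$. If $(\Sigma,W)\sim(\Sigma,W')$ for some windows $W\subset(0,1)$ and $W'\subset(1,\infty)$, then the Theorem holds.*

*Proof.* To a free pair $(\Sigma',[t,\kappa t])$ assign the function $G=(t/T_-)G_{\Sigma'}$. It has no minimal period in $[T_-,T_+]$, and it is unchanged by rescaling.

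Write $G\rightsquigarrow G'$ if some smooth $H$ on $\mathbb C^n\setminus0$ equals $G$ near $0$, equals $G'$ near infinity, has $DH>0$, and has no minimal period in $[T_-,T_+]$. These properties are preserved by $H\mapsto c^{-2}H(c\,\cdot)$. We can therefore glue two such functions along a level set in a large shell where both equal $G'$. Thus $\rightsquigarrow$ is transitive. We show that each move gives $\rightsquigarrow$.

For a slide, the two functions are $c_0G_{\Sigma'}$ and $c_1G_{\Sigma'}$. Take $H=\Phi(G_{\Sigma'})$, where $\Phi(s)=c_0s$ for small $s$, $\Phi(s)=c_1s$ for large $s$, and $\Phi'$ stays sufficiently close to the interval between $c_0$ and $c_1$. Its minimal periods are the actions divided by values of $\Phi'$, so they miss $[T_-,T_+]$.

For a deformation, let $G_\tau$ be the assigned functions. Choose a smooth $\tau:\mathbb R\to[0,1]$ equal to $0$ near $-\infty$ and $1$ near $+\infty$, and set
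$$H_\eta(x)=G_{\tau(\eta\log|x|)}(x).$$
Then $DH_\eta>0$ for small $\eta>0$. Suppose that, for a sequence $\eta\to0$, there are orbits with minimal periods in $[T_-,T_+]$. Rescale them to start on the unit sphere. Along a subsequence, the rescaled Hamiltonians converge in $C^\infty_{\rm loc}$ to some $G_{\tau_*}$. By Lemma 1 the orbits converge to one with a virtual period in $[T_-,T_+]$.

All the $G_\tau$ coincide on a conical neighbourhood of this limit orbit. So the rescaled orbits are eventually orbits of $G_{\tau_*}$, contradicting freeness. Hence $H_\eta$ works for small $\eta$.

The hypothesis now gives $c_0|x|^2\rightsquigarrow c_1|x|^2$ with $c_0<\pi/T_+$ and $c_1>\pi/T_-$. A radial Hamiltonian $\Phi(|x|^2)$ has minimal periods $\pi/\Phi'$. On the inside, glue in a radial function passing from $\Phi(s)=s^2$ to $\Phi(s)=c_0s$, with $0<\Phi'<\pi/T_+$ for $s>0$. On the outside, glue in one passing from $c_1s$ to $s^2$, with $\Phi'>\pi/T_-$. ∎

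For the rest of the paper fix
$$W_0=[\tfrac1{2\kappa},\tfrac12],\qquad W_1=[2,2\kappa],\qquad W_2=[4\kappa,4\kappa^2],\qquad L=5\kappa^2,$$
an integer $N\ge2L$, and a prime $k>8\kappa N$. The small parameter $\varepsilon>0$ is always chosen last.

## 3. Absorbing simple orbits

Let $O\subset\mathbb C^n$ be open, with $n\ge3$. Let $J:O\to\mathbb R$ generate an action of $S^1=\mathbb R/\mathbb Z$ on $O$. Let $f$ be a smooth invariant function, let $A>0$, and let $M$ be a connected component of $\{J=A\}$. We assume:

- (A1) $DJ>0$, and the integral of $\lambda$ along each trajectory of $X_J$ over $0\le t\le1$ equals $J$.
- (A2) Every isotropy group is trivial or $\mathbb Z_k$. The points with isotropy $\mathbb Z_k$, called *exceptional*, form a submanifold of codimension two.
- (A3) The set $C$ of non-exceptional critical points of $f|_M$ is compact, and some exceptional point of $M$ is not critical for $f|_M$.

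**Lemma 3.** *There are a compact invariant neighbourhood $K\subset O$ of $C$, a smooth invariant function $\Delta$ supported in $K$, and $\eta>0$ such that*
$$d(f+\Delta)\wedge dJ\ne0$$
*at every non-exceptional point of $K$ with $|J-A|\le\eta$.*

*Proof.* The flow of an invariant vector field $Z$ with $dJ(Z)=1$ gives equivariant product coordinates $(c,x)\in\mathbb R\times M$ near any compact part of $M$, with $J=c$. Regard $f$ as a family $f_c$ of functions on $M$, for $c$ near $A$. The exceptional set has codimension two in $M$, so its complement $M_0$ is connected. We make three compactly supported changes.

*Step 1.* Add to all $f_c$ a small invariant function supported near $C$ in $M_0$, so that $f_A$ has finitely many critical points on $M_0/S^1$, all nondegenerate.

*Step 2.* At a non-critical exceptional point, choose a slice in $M$ with coordinates $(\zeta,\xi)\in\mathbb C\times\mathbb R^{2n-4}$, in which $\mathbb Z_k$ multiplies $\zeta$ by the $k$-th roots of unity and fixes $\xi$. By invariance, $f_c(\zeta,\xi)-f_c(0,\xi)=O(|\zeta|^2)$.

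Let $\chi$ be a radial cutoff equal to $1$ near $0$. Replace $f_c$ by
$$f_c-\chi\big((\zeta,\xi)/\delta\big)\,\big(f_c(\zeta,\xi)-f_c(0,\xi)\big).$$
This change is $O(\delta)$ in $C^1$, so for small $\delta$ it creates no critical points. Now $f_c$ depends only on $\xi$ on a small open ball $B$ in the slice.

*Step 3.* Let $X=(M_0\cup S^1B)/S^1$, with $(\zeta^k,\xi)$ as a chart on $B/\mathbb Z_k$. Then $X$ is a connected smooth manifold of dimension $2n-2$. The projection to $X$ is smooth, and it is a submersion on $M_0$. By Step 2, $f_c$ descends smoothly to $X$.

The critical points $x_1,\dots,x_m$ of $f_A$ on $X$ are nondegenerate, so they continue to critical points $x_l(c)$ of $f_c$. Since $2n-4>0$, we can choose distinct points $y_1,\dots,y_m$ in $\{\zeta^k=0\}\subset X$. There is a compactly supported diffeomorphism of $X$ taking each $y_l$ to $x_l$. Composing it with small local translations gives a smooth family $\psi_c$, supported in a fixed compact set, with $\psi_c(y_l)=x_l(c)$. Replace $f_c$ by the pullback to $M$ of $f_c\circ\psi_c$.

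Choose a compact invariant set $K_0\subset M$ whose interior contains $C$ and the supports of all three changes. We can choose it to contain no exceptional critical point of the original $f|_M$, since those points form a closed set disjoint from $C$ and these supports.

For small $\eta$ and $|c-A|\le\eta$, the only critical orbits in $K_0$ after Step 2 are the $x_l(c)$. This follows from compactness and nondegeneracy. After Step 3, therefore, $K_0$ contains no non-exceptional critical point.

Let $\Delta$ be the total change multiplied by a cutoff in $c$ that equals $1$ for $|c-A|\le\eta$ and vanishes for $|c-A|\ge2\eta$. Take $K=[A-2\eta,A+2\eta]\times K_0$. ∎

**Lemma 4.** *Fix $p>0$. Suppose that on $O$*
$$H=1+\frac{J-A}{p}+\varepsilon(f+\tau\Delta),\qquad 0\le\tau\le1.$$
*For small $\varepsilon$, uniformly in $\tau$, every closed orbit $\gamma\subset\{H=1\}$ that meets $K$ and has action at most $L$ is an $S^1$-orbit in $K$. Its virtual actions in $(0,L]$ are $A+O(\varepsilon)$ or $A/k+O(\varepsilon)$. If $\tau=1$, it is exceptional and has action $A/k+O(\varepsilon)$.*

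*Proof.* Put $\tilde f=f+\tau\Delta$. The flows of $J$ and $\tilde f$ commute, so
$$\phi_H^t=\phi_J^{t/p}\circ\phi_{\tilde f}^{\varepsilon t}.\tag{2}$$
On a fixed compact invariant neighbourhood of $K$ we have $\lambda(X_H)\ge c>0$ for small $\varepsilon$. By (2), a trajectory starting in $K$ stays there for time $L/c+1$. Hence $\gamma$ has period $T\le L/c$.

Cover $K$ by finitely many slice neighbourhoods. On each slice, $X_{\tilde f}$ induces a vector field equivariant under the isotropy group. By (2), its time-$\varepsilon T$ flow takes a point representing $\gamma$ to a translate of that point under this group. The point therefore has period $k\varepsilon T$.

A nonconstant periodic orbit of a vector field with Lipschitz constant $\ell$ has period at least $2\pi/\ell$ [Y]. So for small $\varepsilon$ the point is stationary. Thus $\gamma$ is an $S^1$-orbit, and $d\tilde f\wedge dJ=0$ along it.

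Let $m\in\{1,k\}$ be the order of its isotropy group. Since $H=1$, we have $J=A+O(\varepsilon)$ on $\gamma$, and its action is $J/m$. Also $T=p/m+O(\varepsilon)$. By (2), the $m$-th power of the monodromy is the identity up to $O(\varepsilon)$.

A root of unity contributing to a virtual action at most $L$ has order at most $2kL/A$. For small $\varepsilon$ it must therefore be an $m$-th root of unity. This gives the assertion on virtual actions. The last assertion follows from Lemma 3. ∎

## 4. Ellipsoids

Consider the ellipsoid $\{\sum I_l/a_l=1\}$, and call the $a_l$ its *axes*. From the explicit linear flow, each virtual action is the least common multiple of some commensurable axes.

Say that an ellipsoid and a window form a pair of *type $j$* if $a_1=\dots=a_j$ lie below the window and all other axes lie above it. Such a pair has no virtual action in the window. Any two pairs of type $j$ are equivalent: rescale to the same window and interpolate the axes linearly.

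By Proposition 2, it suffices to prove that type $0$ is equivalent to type $n$.

**Proposition 5.** *For $2\le j\le n$, type $j-1$ is equivalent to type $j$.*

*Proof.* For $0\le\sigma\le1$ put
$$J=k(I_1+\dots+I_{j-1})+I_j,\qquad f_\sigma=\sigma I_1+I_j+\dots+I_n,\qquad E_\sigma=\{J+\varepsilon f_\sigma=1\}.$$
The first $j-1$ axes of $E_\sigma$ are $1/k+O(\varepsilon)$. The $j$-th is $1/(1+\varepsilon)$, and the others are $1/\varepsilon$.

If two of the first $j$ axes have a common multiple at most $L$, their ratio is a fraction with bounded numerator and denominator. For small $\varepsilon$ it is therefore exactly $1$, $k$ or $1/k$. The last two ratios do not occur. Hence all virtual actions in $(0,L]$ are $1/k+O(\varepsilon)$ or $1+O(\varepsilon)$, and the only closed orbit with action near $1$ is the $z_j$-circle.

Apply §3 with $O=\{J>0\}$, $f=f_1$ and $A=p=1$. The exceptional set is $\{z_j=0\}$, and $C$ is the $z_j$-circle in $\{J=1\}$. If $j<n$, an exceptional point with $z_n\ne0$ is non-critical. If $j=n\ge3$, an exceptional point with $z_1z_2\ne0$ is non-critical. So (A1)–(A3) hold.

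The functions $J+\varepsilon(f_1+\tau\Delta)$ are starlike for small $\varepsilon$. Their closed orbits that miss $K$ are orbits of $E_1$, other than its $z_j$-circle. Together with Lemma 4, this shows that they have no virtual actions in $W_0\cup W_1$.

At $\tau=1$, the hypersurface $\widehat\Sigma$ has no action in $(\frac1{4\kappa},L)$. Consequently
$$(E_0,W_0)\sim(E_1,W_0)\sim(\widehat\Sigma,W_0)\sim(\widehat\Sigma,W_1)\sim(E_1,W_1)\sim(E_0,W_1).$$
The first pair has type $j-1$.

Now decrease the axis $a_j$ of $E_0$ to $1/k$. The only possible virtual action in $(1,L]$ is the least common multiple of $a_j$ and $1/k$. It occurs for finitely many values of $a_j$, and each time it misses one of the disjoint windows $W_1,W_2$. At all other values of $a_j$ we may slide between these windows. We can thus pass each of the finitely many values by a deformation, and we end at a pair of type $j$. ∎

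## 5. The first axis

It remains to prove that type $0$ is equivalent to type $1$. Now there is no short orbit into which to absorb the others, so we must create some.

Write $z=(z_1,z_2)$, $z_3=u+iv$ and $I_*=I_3+\dots+I_n$. Then $\dot u=-\partial_vH$ and $\dot v=\partial_uH$.

### 5.1. Integrable models

List the fractions in $(0,1]$ with denominator at most $N$ as
$$1=\theta_1>\dots>\theta_r,\qquad\theta_j=q_j/p_j\ \text{ in lowest terms}.$$
Choose a smooth concave function $g$ on $[0,\infty)$ with these properties:

- $g(0)=0$, and $g'=1/(8N)$ on $[\frac15,\infty)$.
- Each $Z_j=\{g'=\theta_j\}$ is an interval of positive length, and $0\in Z_1$.
- For $2\le j\le r$, $g'$ is constant near some point $\sigma_j$ strictly between $Z_{j-1}$ and $Z_j$.

Put $\sigma_1=0$ and $\sigma_{r+1}=1$. For $1\le l\le r+1$, let $g_l$ equal $g$ on $[\sigma_l,\infty)$, and equal the tangent line of $g$ at $\sigma_l$ on $[0,\sigma_l]$. Then $g_l$ is smooth and concave, $g_1=g$, and $g_{r+1}$ is affine. Write $g(s)=\theta_js+b_j$ on $Z_j$. Concavity gives
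$$0\le g_l(s)-sg_l'(s)\le\tfrac15,\qquad g_l(s)\le\tfrac15+\tfrac{s}{8N},\qquad g_l(s)\le\theta_js+b_j\quad(j\ge l).\tag{3}$$

Put $s_1=0$, and for $j\ge2$ choose $s_j$ in the interior of $Z_j$. Choose a smooth compactly supported $\varphi$ equal to $-(s-s_j)^2$ near each $Z_j$. Define
$$h_l=I_1+g_l(I_2),\qquad F=\varphi(I_2)+I_*,\qquad B_l=h_l+\varepsilon F.$$
For real $\alpha\in[l,l+1]$, define $g_\alpha$ and $B_\alpha$ by linear interpolation. The $B_\alpha$ are starlike for small $\varepsilon$. Finally, set
$$C_j=\{z: I_2=s_j,\ I_1=1-g(s_j)\},\qquad A_j=p_j(1-b_j)\in[\tfrac45p_j,p_j].$$
We also regard $C_j$ as a subset of $\mathbb C^2\times0\subset\mathbb C^n$.

**Lemma 6.** *For small $\varepsilon$ we have $\lambda(X_{B_\alpha})\in[\frac34,\frac54]$ on $\{B_\alpha=1\}$. Let $\gamma$ be a closed orbit there of action at most $L$.*

(a) *If $\alpha\in[l,l+1]$, then either $\gamma\subset C_j$ for some $j>l$, or its virtual actions in $(0,L]$ lie in $[\frac34,\frac54]\cup[\frac34p_l,\frac54p_l]$.*

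(b) *If $\alpha=l$, then $\gamma$ is the $z_1$-circle or lies in some $C_j$ with $j\ge l$. For $l=1$, the $z_1$-circle is $C_1$.*

*Proof.* Put $\hat g=g_\alpha+\varepsilon\varphi$. On the level set,
$$\lambda(X_{B_\alpha})=1-\hat g(I_2)+I_2\hat g'(I_2),$$
so the first claim follows from (3). Thus $\gamma$ has period at most $4L/3\le N$. The same bound holds for the virtual periods corresponding to virtual actions at most $L$.

The frequencies are $1,\hat g'(I_2),\varepsilon,\dots,\varepsilon$. Hence $I_*=0$ on $\gamma$, and the frequency $\varepsilon$ contributes to none of these virtual periods. If $z_1=0$, the action would be $I_2\ge6N>L$.

There remain two cases. If $z_1z_2\ne0$, then $\hat g'(I_2)$ is a fraction whose denominator is the period, and the monodromy in the $z$-variables is unipotent. If $z_2=0$, the period is $1$, and the only other possible virtual period at most $N$ is the denominator of $\hat g'(0)$.

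On $[0,\sigma_{l+1}]$, the slope $\hat g'$ is within $O(\varepsilon)$ of $[g'(\sigma_{l+1}),g'(\sigma_l)]$. So the only fraction with denominator at most $N$ that it can equal is $\theta_l$.

The function $g'+\varepsilon\varphi'$ equals such a fraction only at the points $s_j$. Indeed, near $Z_j$ we have $(g'-\theta_j)(s_j-s)\ge0$ and $\varphi'=2(s_j-s)$, while elsewhere $g'$ is bounded away from these fractions. Since $g_\alpha=g$ on $[\sigma_{l+1},\infty)$, this proves (a).

For (b), note also that $g_l=g$ on $[\sigma_l,\infty)$, and that for $l\ge2$ its constant slope on $[0,\sigma_l]$ is not one of these fractions. ∎

### 5.2. Connecting two circle actions

Fix $j$ and write $p,q,A$ for $p_j,q_j,A_j$. On $\mathbb C^2$ put
$$J^-=pI_1+qI_2,\qquad J^+=kI_1+(p+q-k)I_2.$$
Both pairs of weights are coprime, and both have sum $p+q$.

**Lemma 7.** *There are smooth families of embedded loops $\gamma_\tau$, open tubes $U_\tau\supset\gamma_\tau$ in $\mathbb C^2$, and functions $J^\tau$ on $U_\tau$, for $0\le\tau\le1$, such that:*

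(a) *$J^\tau$ generates a free circle action on $U_\tau$, and $\gamma_\tau$ is an orbit on which $J^\tau=A$. Every orbit has action $J^\tau$ and satisfies $\oint\partial_\tau J^\tau\,dt=0$.*

(b) *On $\gamma_\tau$ we have $\lambda(\dot\gamma_\tau)>0$, $I_1<\frac14$ and $I_2<2N$.*

(c) *The families are constant near $\tau=0,1$, with $J^0=J^-$ on $U_0$ and $J^1=J^+$ on $U_1$. Also $z_1z_2\ne0$ on $\gamma_0$ and $\gamma_1$.*

*Proof.* Write $e_m(t)=e^{2\pi imt}$ and take $\delta>0$ small. Concatenate the following three paths of loops, with $s$ running from $0$ to $1$ in each:
$$\big(\delta((1-s)e_p+se_k),\ e_q\big),$$
$$\big(((1-s)\delta+s)e_k,\ (1-s+s\delta)e_q\big),$$
$$\big(e_k,\ \delta((1-s)e_q+se_{p+q-k})\big).$$
For small $\delta$, all these loops satisfy $\lambda(\dot\gamma)>0$. Dilate each to have action $A$. As $\delta\to0$, they then satisfy $I_1\le A/k+o(1)$ and $I_2\le A/q+o(1)$, which gives (b).

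The end loops are embedded orbits of $J^-$ and $J^+$. Make the path smooth, and constant near its ends. A generic small perturbation away from the ends makes every loop embedded, because a double point imposes four equations on three parameters. Dilate again to restore the action. This defines $\gamma_\tau$.

Writing $\dot\gamma_\tau=(\xi_1,\xi_2)$, put
$$\mathbf n_\tau(t)=e_{p+q}(t)\,\frac{(-\bar\xi_2,\bar\xi_1)}{|\dot\gamma_\tau|}.$$
This unit vector is Hermitian orthogonal to $\dot\gamma_\tau$. Give $S^1\times\mathbb R\times\mathbb C$ the form $d\rho\wedge dt+\omega_{\mathbb C}$. The map
$$(t,\rho,\zeta)\longmapsto\gamma_\tau(t)-\rho\,\frac{i\dot\gamma_\tau}{|\dot\gamma_\tau|^2}+\zeta\,\mathbf n_\tau(t)$$
is symplectic along the core $\rho=\zeta=0$. At the two ends it intertwines translation in $t$ with the flows of $J^-$ and $J^+$, because their weights sum to $p+q$.

Apply Moser's argument, using the primitive given by the radial homotopy operator in $(\rho,\zeta)$. It corrects these maps to symplectic embeddings $\Psi_\tau$ of a fixed thin tube, without changing them on the core. The procedure is smooth in $\tau$ and preserves equivariance. Let $U_\tau$ be the image and put $J^\tau=A+\rho\circ\Psi_\tau^{-1}$. Then (c) holds.

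By Stokes' theorem, the orbit $c_\tau=\Psi_\tau(\cdot,\rho,\zeta)$ has action $A+\rho$. Differentiating this identity and $J^\tau(c_\tau)=A+\rho$ in $\tau$ gives
$$0=\oint\omega(\partial_\tau c_\tau,\dot c_\tau)\,dt=\oint dJ^\tau(\partial_\tau c_\tau)\,dt=-\oint\partial_\tau J^\tau\,dt.\qquad∎$$

We now use $v$ as the parameter. Choose $2<v^-<v^+-2$ and a smooth function $\tau(v)\in[0,1]$, equal to $0$ for $v\le v^-+1$ and to $1$ for $v\ge v^+-1$. By taking $v^+$ large, we can make $|v\tau'(v)|$ as small as we wish. Define
$$J_j(z,v)=\begin{cases}J^-(z),&v<v^-+1,\\ J^{\tau(v)}(z),&z\in U_{\tau(v)},\\ J^+(z),&v>v^+-1.\end{cases}$$
The definitions agree on overlaps.

Regard $J_j$ as a function on an open subset of $\mathbb C^n$. Its flow fixes $v,z_4,\dots,z_n$, moves $z$ with period one, and satisfies $\dot u=-\partial_vJ_j$. By Lemma 7(a), $u$ also returns at time one. So $J_j$ generates a circle action, which commutes with translation in $u$. Since $v$ is constant along trajectories, the integral of $\lambda$ over time one equals $J_j$.

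Put $\Lambda_j=1+(J_j-A_j)/p_j$, and let $f_j$ be the average of $F$ over this circle action. By (3),
$$\Lambda_j=I_1+\theta_jI_2+b_j\ge h_l\quad\text{and}\quad f_j=F\qquad\text{for }v<v^-+1,\ l\le j.\tag{4}$$

Let $\Gamma_j\subset\mathbb C^2\times\mathbb R_v$ be the union of the three sets
$$\{J^-=A,\ I_2\text{ between }s_j\text{ and }I_2(\gamma_0)\}\times\{v^-\},$$
$$\bigcup_{v^-\le v\le v^+}\gamma_{\tau(v)}\times\{v\},\qquad\qquad \{J^+=A,\ I_2\le I_2(\gamma_1)\}\times\{v^+\}.$$
It is compact, connected and invariant, and $\Lambda_j=1$ on it. On the last two sets, $h_l\le\frac14+\frac15+\frac14<\frac34$ for all $l$.

Take $|v\tau'|$ sufficiently small. By Lemma 7(b), $\Gamma_j$ then has a relatively compact invariant neighbourhood $V_j\subset\{v^--1<v<v^++1\}$ on whose closure
$$z\ne0,\qquad DJ_j>0,\qquad|\partial_vJ_j|<\tfrac12,\qquad \Lambda_j-h_l\ge\tfrac14\ \text{ wherever }v\ge v^-+1.\tag{5}$$
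Over $V_j$, the coordinate $u$ varies by less than $\frac12$ along each orbit. There $f_j-F$ depends only on $(z,u,v)$ and is affine in $u$, and
$$\partial_uf_j\ge2\pi(u-\tfrac12).\tag{6}$$

Carry out this construction for $j=1,\dots,r$ in turn, choosing the intervals $[v_j^--1,v_j^++1]$ pairwise disjoint.

### 5.3. Inserting the circle actions

Choose cutoffs $\chi_j,\tilde\chi_j\in C_c^\infty(V_j)$ with values in $[0,1]$, such that $\tilde\chi_j=1$ near $\Gamma_j$ and $\chi_j=1$ near $\operatorname{supp}\tilde\chi_j$. Choose smooth functions $w,\beta$ on $\mathbb R$ such that:

- $w=0$ on $(-\infty,0]$, $w'>0$ on $(0,\infty)$, and $w'=1$ on $[1,\infty)$;
- $\beta$ is nondecreasing, $\beta=0$ on $(-\infty,1]$, and $\beta=1$ on $[2,\infty)$.

For $R\ge1$ and $1\le l\le r+1$, define
$$H_l=B_l+w\Big(u-R-4\sum_{j=1}^r\tilde\chi_j\Big)+\beta(u-R)\sum_{j\ge l}\chi_j\,(\Lambda_j+\varepsilon f_j-B_l).\tag{7}$$
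Define $H_\alpha$ by linear interpolation. Note that $H_\alpha=B_\alpha$ for $u\le R$.

**Lemma 8.** *There is $R$ such that, for all small $\varepsilon$, every $H_\alpha$ is starlike and its closed orbits on $\{H_\alpha=1\}$ of action at most $L$ lie in $\{u<R\}$. The same holds for convex combinations of $H_\alpha$ and $B_\alpha$.*

*Proof.* *Starlikeness.* It suffices to treat $H_l$. We have $H_l(0)<1$ and $H_l\ge B_l-\mathrm{const}\cdot(1+|u|)$, so $H_l\to\infty$. Let $S=\bigcup_j\operatorname{supp}\chi_j$. If $u\le R$ or $(z,v)\notin S$, then $DH_l=DB_l+uw'(u-R)>0$ off the origin.

Now let $(z,v)\in S$ and $y=u-R\ge0$. At $\varepsilon=0$, formula (7) is a function $Q(z,y,v)$ independent of $R$. Writing $D'=z\cdot\nabla_z+v\partial_v$, we have
$$DQ=D'Q+(R+y)\,\partial_yQ.$$
By (4) and (5), $\partial_yQ\ge0$.

Suppose $\partial_yQ=0$ at a point. Then $w'$ vanishes there, so $y\le4\sum\tilde\chi_j$. Hence either $y=0$, or some $\chi_j$ is identically $1$ nearby. In both cases $D'Q$ is $D'h_l$ or a convex combination of $D'h_l$ and $D'\Lambda_j$. It is therefore positive by (5).

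By compactness, we can fix $R$ so large that $DQ\ge c>0$ for $(z,v)\in S$ and $0\le y\le5$. For $y\ge5$ we have $\partial_yQ=1$, and $D'Q$ is independent of $y$, so this bound persists.

The coefficient of $\varepsilon$ in $DH_l$ is at least $2\pi u^2-\mathrm{const}\cdot(1+|u|)$ on this region, hence bounded below. So $DH_l>0$ for small $\varepsilon$.

*Closed orbits.* We have
$$\partial_uH_l=w'+\beta'\sum_{j\ge l}\chi_j\big(\Lambda_j-h_l+\varepsilon(f_j-F)\big)+\varepsilon\Big[\Big(1-\beta\sum_{j\ge l}\chi_j\Big)2\pi u+\beta\sum_{j\ge l}\chi_j\,\partial_uf_j\Big].$$
The middle term is nonnegative for small $\varepsilon$, by (4), (5) and the compact support of $\beta'$. The bracket is positive for $u>0$, by (6). Thus $\dot v>0$ on $\{u>0\}$ for every Hamiltonian in the statement.

A closed orbit reaching $\{u\ge R\}$ must therefore also meet $\{u\le0\}$. It crosses the strip $0\le u\le1$, where it is a trajectory of $B_\alpha$ on the level $1$. There $|\dot u|=2\pi\varepsilon|v|=O(\sqrt\varepsilon)$, and action accumulates at rate at least $\frac34$. For small $\varepsilon$ its action exceeds $L$. ∎

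In particular, Lemma 6 describes the closed orbits of $H_\alpha$ of action at most $L$, including their virtual actions.

### 5.4. Applying the absorption lemma

Let $Y_j\subset\{z_4=\dots=z_n=0\}$ be the union of

- $C_j\times\{u=0,\ 0\le v\le v_j^-\}$;
- $C_j\times\{0\le u\le R+3,\ v=v_j^-\}$;
- the $J_j$-orbits through $\{(z,v)\in\Gamma_j,\ u=R+3\}$.

Each $Y_j$ is compact, connected, invariant and contained in $\{J_j=A_j\}$. The $Y_j$ are pairwise disjoint, because the $s_j$ are distinct and the $v$-intervals are disjoint.

On a neighbourhood of $Y_j$ independent of $\varepsilon$,
$$H_l=\Lambda_j+\varepsilon f_j\qquad\text{for all }l\le j.\tag{8}$$
Indeed, the $w$-term in (7) vanishes near $Y_j$. Near the first two pieces, $B_l=\Lambda_j+\varepsilon f_j$ and the last term of (7) vanishes. Near the third, $\beta=\chi_j=1$.

Choose pairwise disjoint, small invariant neighbourhoods $O_j$ of the $Y_j$ on which (8) holds. Let $M_j$ be the component of $O_j\cap\{J_j=A_j\}$ containing $Y_j$. We verify the hypotheses of §3 for $J_j$ and $f_j$.

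(A1) The action identity was shown in §5.2. Positivity follows from (5), and from $DJ^-=2J^-$ near the first two pieces.

(A2) The action on $O_j$ is free, except on $\{z_2=0\}$ near $v=v_j^+$. There $J_j=J^+$ and $z_1\ne0$, so the isotropy is $\mathbb Z_k$. The set $Y_j$ contains such points.

(A3) The vector $\partial_u$ is tangent to $M_j$, and $\partial_uf_j\neq0$ for $u\ne0$, by (4) and (6). In particular, no exceptional point is critical. Near $u=0$ we have $J_j=J^-$ and $f_j=-(I_2-s_j)^2+I_*$. So the critical set of $f_j|_{M_j}$ is exactly $C_j$.

Lemma 3 gives compact neighbourhoods $K_j\subset O_j$ of $C_j$ and functions $\Delta_j$. Put
$$\widehat H_l=H_l+\varepsilon\sum_{j\ge l}\Delta_j,\qquad\widehat\Sigma_l=\{\widehat H_l=1\}\qquad(1\le l\le r+1).$$

### 5.5. The sequence of moves

Since $A_j/k<1/(8\kappa)$, Lemmas 4, 6(b) and 8 give, for small $\varepsilon$:
$$\widehat\Sigma_1\text{ has no action in }(\tfrac1{4\kappa},L),\qquad\text{and no }\widehat\Sigma_l\text{ has an action in }(\tfrac54,L).\tag{9}$$

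For $l\le r$, join $\widehat H_l$ to $\widehat H_{l+1}$ by a path in two halves:
$$H_l+\varepsilon\tau\Delta_l+\varepsilon\sum_{j>l}\Delta_j\quad(\tau\text{ from }1\text{ to }0),\qquad H_\alpha+\varepsilon\sum_{j>l}\Delta_j\quad(\alpha\text{ from }l\text{ to }l+1).$$
These functions are starlike for small $\varepsilon$, by Lemma 8, (8) and (A1). Along this path, each closed orbit of action at most $L$ is of one of three kinds.

1. It meets $K_j$ for some $j>l$. By Lemma 4 it lies in $K_j$ and has action below $\frac1{4\kappa}$. Any other virtual action in $(0,L]$ is $A_j+O(\varepsilon)>\frac34$. By (8), the Hamiltonian near this orbit does not change along the path.
2. It meets $K_l$ during the first half. By Lemma 4, its virtual actions in $(0,L]$ lie below $\frac1{4\kappa}$ or in $[\frac34p_l,\frac54p_l]$.
3. It is an orbit of $B_\alpha$, with the same monodromy, and lies in no $C_j$ with $j>l$. By Lemma 6(a), its virtual actions in $(0,L]$ lie in $[\frac34,\frac54]\cup[\frac34p_l,\frac54p_l]$.

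The interval $[\frac34p_l,\frac54p_l]$ has endpoint ratio less than $2$, so it misses one of $W_1,W_2$. Call that window $W^{(l)}$. The list shows that both halves of the path are deformation moves for $W_0$ and for $W^{(l)}$. By (9), we may slide between $W_1$ and $W_2$ at either end. Therefore
$$(\widehat\Sigma_l,W_0)\sim(\widehat\Sigma_{l+1},W_0),\qquad(\widehat\Sigma_l,W_1)\sim(\widehat\Sigma_{l+1},W_1).$$

Finally, interpolate linearly from $\widehat H_{r+1}=H_{r+1}$ to $B_{r+1}$, and then scale the term $\varepsilon\varphi$ down to zero. Throughout, the frequency of $z_2$ in the integrable model is $1/(8N)+O(\varepsilon)$. By Lemma 8 and the proof of Lemma 6, the only virtual action in $(0,L]$ is $a=1-g_{r+1}(0)\in[\frac45,1]$.

The endpoint is the ellipsoid $E$ with axes $a,\ 8Na,\ a/\varepsilon,\dots,a/\varepsilon$. Using the first statement of (9) for the middle slide, we obtain
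$$(E,W_0)\sim(\widehat\Sigma_{r+1},W_0)\sim(\widehat\Sigma_1,W_0)\sim(\widehat\Sigma_1,W_1)\sim(\widehat\Sigma_{r+1},W_1)\sim(E,W_1).$$
The first pair has type $0$ and the last has type $1$.

By Proposition 5, type $0$ is therefore equivalent to type $n$. Proposition 2 now proves the Theorem. ∎
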